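\documentclass[10pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defin}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand\Rb{\mathbb{R}}
\newcommand\Cb{\mathbb{C}}
\newcommand\tr{\operatorname{tr}}
\newcommand\sgn{\operatorname{sgn}}
\newcommand\Var{\operatorname{Var}}
\newcommand\be{\begin{equation}}
\newcommand\eb{\end{equation}}

\title{On the universal terms in the mutual information\\ of the free Dirac field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the vacuum mutual information of the free massless Dirac field between a ball and the exterior of a slightly larger concentric ball. We prove that, after the area term, its expansion contains the three-sphere free energy $F$ in $2+1$ dimensions and the conformal anomaly $a$ in $3+1$ dimensions. This establishes, for this field, the formula proposed by Casini, Huerta, Myers and Yale and its four-dimensional analogue. Each partial wave is described by a Fredholm determinant attached to two branch points of imaginary flux on the hyperbolic plane. We compare this determinant with its flat space limit, uniformly in the flux and in the distance, and compute the difference at short distance from the one-vortex problem.
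\end{abstract}

\tableofcontents

\section{Introduction}
The entanglement entropy of an interval in a two-dimensional conformal field theory has been used to measure the central charge ever since \cite{hlw}. In space dimension $d>1$ its counterpart is the entropy of a ball of radius $R$. With a short-distance cutoff $\delta$, formal arguments \cite{sol,chm} give
\[
c\,\frac R\delta-F+\ldots\quad(d=2),\qquad\qquad
c\,\frac{R^2}{\delta^2}-4a\ln\frac R\delta+\ldots\quad(d=3),
\]
where $F$ is the free energy on the three-sphere and $a$ is the coefficient of the Euler anomaly. These formulas underlie the entropic derivations of the $F$-theorem \cite{ch12} and of the $a$-theorem \cite{ctt}.

They cannot be taken literally. The entropy of a local algebra is infinite, and changing $R$ by an amount of order $\delta$ changes the constant called $F$. Casini, Huerta, Myers and Yale \cite{chmy} therefore proposed to use the mutual information $I$ of the regions
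\be\label{regions}
|\mathbf x|<R-\varepsilon/2\qquad\text{and}\qquad|\mathbf x|>R+\varepsilon/2 .
\eb
This is a relative entropy, and its definition needs no cutoff. They argued that for $d=2$ one has $I=\kappa R/\varepsilon-2F+o(1)$, and tested the proposal in holography, in a solvable model and numerically for a free scalar. For $d=3$ the corresponding prediction is a term $-8a\ln(R/\varepsilon)$. Such statements are not automatic: for the free Maxwell field the logarithmic coefficient is found to differ from the anomaly \cite{chmp}.

Rigorous work has not reached these terms. Longo and Xu \cite{lx} computed the mutual information of chiral free fermions. In higher dimensions there are bounds on entanglement measures \cite{hs}, and there is an area law for the Dirac vacuum with a momentum cutoff \cite{fls}. At a formal level, the area coefficient of a free field is obtained by dimensional reduction \cite{ch09}, and the universal terms by a regularized sum over partial waves \cite{hv}. We know of no proof of either prediction for any quantum field.

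Our approach comes from Lisovyy's study \cite{lis} of the Palmer--Beatty--Tracy tau function \cite{pbt} of the Dirac operator on the hyperbolic disk. There the two branch points are placed on a geodesic, and the boundary projections are diagonalized by translations along it. The tau function becomes a determinant $\det(1-\alpha\delta)$ built from two one-vortex problems, which are solved by Sommerfeld-type contour integrals. Each partial wave of the massless Dirac field is a Dirac field on the hyperbolic plane, with the angular momentum as its mass, and the two spheres in (\ref{regions}) become two branch points. We apply the construction to imaginary fluxes and obtain the following.

\begin{thm}\label{main}
Let $I$ be the vacuum mutual information of the regions (\ref{regions}) for the free massless Dirac field, with two components if $d=2$ and four if $d=3$. Put $l=\ln\frac{2R+\varepsilon}{2R-\varepsilon}$. Then $I$ is finite and
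\be\label{exact}
I=-\sum_\mu g(\mu)\int_0^\infty\ln\tau_\mu(s,l)\,\frac{\pi\,ds}{\sinh^2\pi s},
\eb
where $\tau_\mu$ is the Fredholm determinant (\ref{fred}). For $d=2$ the sum is over $\mu=\frac12,\frac32,\ldots$ with $g=2$, and for $d=3$ it is over $\mu=1,2,\ldots$ with $g=4\mu$. As $\varepsilon/R\to0$,
\begin{align}
I&=\kappa_2\,\frac R\varepsilon-2\left(\frac{\ln2}{4}+\frac{3\zeta(3)}{8\pi^2}\right)+o(1)&&(d=2),\label{d2}\\
I&=\kappa_3\,\frac{R^2}{\varepsilon^2}-\frac{11}{45}\ln\frac R\varepsilon+o\left(\ln\frac R\varepsilon\right)&&(d=3).\label{d3}
\end{align}
Here $\kappa_2=2\int_0^\infty\phi(x)\,dx$ and $\kappa_3=4\int_0^\infty x\phi(x)\,dx$ are finite and positive, and $\phi(x)$ is the mutual information of two half-lines at distance $x$ for the Dirac field of unit mass on the line.
\end{thm}

The bracket in (\ref{d2}) is the value of $F$ for a Dirac fermion \cite{kps}, and $11/45=8a$ for the Dirac anomaly $a=11/360$. Thus both predictions hold for this field. Neither value is an input to the proof.

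The difficulty is one of uniformity. About $R/\varepsilon$ values of $\mu$ contribute to (\ref{exact}), so the error in each of them must be summable. Moreover, the one-vortex resolvents grow like $e^{2\pi s}$, which cancels the decay of the weight in (\ref{exact}). We use the purity of the vacuum to write the variation of $\ln\tau$ as a sum of boundary terms which grow only like $e^{\pi s}$. This is related to Widom's formula for block Toeplitz determinants \cite{widom}, and it plays the role of the bounds on entangling rates in \cite{vmv}.

Section~2 reduces the problem to partial waves and solves the one-vortex problem. Section~3 introduces the tau function, proves (\ref{exact}) and describes how the tau function depends on the mass. The comparison with flat space occupies Section~4, and the sums over partial waves are evaluated in Section~5. An estimate for Hankel operators is proved in the Appendix.

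\section{One-vortex problem in a partial wave}
\subsection{Preliminaries}
Let $H=-i\boldsymbol\alpha\cdot\nabla$ be the massless Dirac hamiltonian and $S=\sgn H$. The vacuum is the gauge-invariant quasi-free state with covariance $(1-S)/2$. For an operator $T$ we write $T_V$ for its compression to a closed subspace $V$, and $T_{VV'}$ for its block from $V'$ to $V$. A region is identified with the space of $L^2$ spinors supported in it.

The modes in a finite-dimensional subspace $V$ have entropy $\mathcal S(V)=\tr\eta(S_V)$, where
\be\label{eta}
\eta(c)=-\frac{1+c}2\ln\frac{1+c}2-\frac{1-c}2\ln\frac{1-c}2
=\ln2+\frac12\int_0^1\ln(1-t^2c^2)\,\frac{dt}{t^2}.
\eb
The second equality follows by comparing power series in $c$. The mutual information of two disjoint regions is
\be\label{midef}
I=\sup\bigl\{\mathcal S(V_1)+\mathcal S(V_2)-\mathcal S(V_1\oplus V_2)\bigr\},
\eb
the supremum being over finite-dimensional subspaces $V_1$, $V_2$ of the first and the second region. This is Araki's relative entropy of the vacuum with respect to the product of its restrictions, cf.~\cite{lx}.

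Throughout, we use the notation
\[
t=\tanh\pi s,\qquad W=1+tS,\qquad \varpi(t)=\frac{t^2}{\sqrt{1-t^2}} .
\]
Thus $dt/t^2=\pi\,ds/\sinh^2\pi s$ and $\int_0^1\varpi(t)\,dt/t^2=\pi/2$. For a unit vector $e\in V$ put
\[
q(V,e)=\langle e,W_V^{-1}e\rangle=\sup_{0\ne\psi\in V}\frac{|\langle e,\psi\rangle|^2}{\langle\psi,W\psi\rangle}.
\]
Constants $C$, and those implied by $O(\cdot)$, are absolute unless stated otherwise.

\subsection{Radial hamiltonians and boundary projections}
Separation of the angular variables \cite{thaller} decomposes $H$ into copies of
\[
H_\mu=\begin{pmatrix}0&\partial_r+\mu/r\\-\partial_r+\mu/r&0\end{pmatrix}
\quad\text{on }L^2(\Rb_+;\Cb^2),
\]
with the values of $\mu$ and the multiplicities $g(\mu)$ listed in Theorem~\ref{main}. The decomposition commutes with multiplication by radial functions. We consider $H_\mu$ for all real $\mu\ge\frac12$.

Let $(\mathcal H_\nu\psi)(\omega)=\int_0^\infty\sqrt{\omega r}\,J_\nu(\omega r)\psi(r)\,dr$ be the Hankel transform. The unitary map
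\be\label{energy}
(\psi_1,\psi_2)\mapsto 2^{-1/2}\bigl[\mathcal H_{\mu-1/2}\psi_1(|\omega|)+\sgn\omega\;\mathcal H_{\mu+1/2}\psi_2(|\omega|)\bigr]\in L^2(\Rb)
\eb
turns $H_\mu$ into multiplication by $\omega$.

We scale the inner radius to $1$ and pass to the variable $x=\ln r$ by the unitary map $\psi(r)\mapsto e^{x/2}\psi(e^x)$. The two regions and the gap between them become
\[
A=(-\infty,0),\qquad B=(l,\infty),\qquad J=(0,l).
\]
For a real function $\theta(p)$, let $S[\theta]$ be the operator acting on $e^{ipx}$ by the matrix
$\left(\begin{smallmatrix}0&e^{i\theta(p)}\\e^{-i\theta(p)}&0\end{smallmatrix}\right)$.
It satisfies $S[\theta]^2=1$ and anticommutes with $\sigma_3=\mathrm{diag}(1,-1)$.

\begin{prop}
One has $\sgn H_\mu=S[\theta_\mu]$, where
\be\label{symbol}
e^{i\theta_\mu(p)}=\frac{G(\mu+ip)}{G(\mu-ip)},\qquad G(z)=\frac{\Gamma(z/2+3/4)}{\Gamma(z/2+1/4)},
\eb
\be\label{theta}
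\theta_\mu(p)=\int_0^\infty\frac{e^{-\mu x}\sin px}{x\cosh(x/2)}\,dx .
\eb
\end{prop}
$\blacksquare$ By (\ref{energy}), $\sgn H_\mu$ is off-diagonal with upper right entry $\mathcal H_{\mu-1/2}\mathcal H_{\mu+1/2}$. The Mellin transform of $J_\nu$ gives
\[
\mathcal H_\nu\,r^{-1/2+ip}=2^{ip}\,\frac{\Gamma((\nu+1+ip)/2)}{\Gamma((\nu+1-ip)/2)}\;\omega^{-1/2-ip},
\]
whence (\ref{symbol}). The integral representation of the digamma function gives $(\ln G)'(z)=\int_0^\infty e^{-zx}dx/(2\cosh\frac x2)$, and (\ref{theta}) follows. $\square$\vspace{0.2cm}

The sign of the Dirac hamiltonian of mass $m$ on the line is $S[\theta^0_m]$, with
\be\label{flat}
\theta^0_m(p)=\arctan\frac pm=\int_0^\infty\frac{e^{-mx}\sin px}{x}\,dx .
\eb
\textbf{Remark}. In Euclidean time, $H_\mu$ defines an operator conformal to the Dirac operator of mass $\mu$ on the hyperbolic plane of curvature $-1$. The variable $x$ is arclength along a geodesic, and $(1\pm S)/2$ are the projections on boundary values of solutions on its two sides, as in \cite{lis}. Inverting $W_A$ solves the Dirac equation with a jump $e^{2\pi s}$ across $A$, that is, with one vortex of imaginary flux. The proofs below do not depend on this interpretation.

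\subsection{One-vortex resolvent}
We need only one matrix element of $W_A^{-1}$. Let
\be\label{e}
e(x)=\sqrt{2\mu+1}\,\bigl(e^{(\mu+1/2)x}\,\mathbf 1_{x<0},\,0\bigr).
\eb
This unit vector is the restriction to $A$ of the zero-energy solution $(r^\mu,0)$.

\begin{prop}\label{onev}
For $S=S[\theta_\mu]$,
\[
q(A,e)=\cosh\pi s\;\frac{|\Gamma(\mu+1+is)|^2}{\Gamma(\mu+1)^2}.
\]
\end{prop}
$\blacksquare$ We use the Paley--Wiener theorem for the Hankel transform \cite{griffith}: for $\nu\ge0$, $\mathcal H_\nu$ maps $L^2(0,1)$ onto the set of functions $\omega^{\nu+1/2}v(\omega)\in L^2(\Rb_+)$ with $v$ even, entire and of exponential type at most $1$. Hence (\ref{energy}) maps $A$ onto the functions $|\omega|^\mu v(\omega)\in L^2(\Rb)$ with $v$ entire of type at most $1$. Under this map $v(0)$ is a fixed nonzero multiple of $\langle e,\psi\rangle$. Therefore
\be\label{extremal}
q(A,e)=c_\mu\cosh\pi s\;\sup_v\frac{|v(0)|^2}{\int|v|^2w\,d\omega},\qquad w(\omega)=|\omega|^{2\mu}e^{\pi s\sgn\omega},
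\eb
with $c_\mu$ independent of $s$.

The extremal function is the superposition of plane waves
\[
k(\omega)=\int_{-1}^1(1-y)^{\mu-is}(1+y)^{\mu+is}e^{i\omega y}\,dy .
\]
On the real axis $k$ is real and $O(|\omega|^{-\mu-1})$, so it is admissible in (\ref{extremal}). For $\pm\operatorname{Im}\omega>0$ define
\[
k_\pm(\omega)=(\mp i\omega)^{2\mu}\int_1^\infty(y-1)^{\mu\mp is}(y+1)^{\mu\pm is}e^{\pm i\omega y}\,dy .
\]
Rotating the ray of integration extends $k_\pm$ continuously to the closed half-planes with the origin removed. There $k_\pm=O_{\mu,s}(|\omega|^{\mu-1}e^{-|\operatorname{Im}\omega|})$ at infinity, and $\omega k_\pm(\omega)\to\pm i\Gamma(2\mu+1)$ at the origin.

In the integral for $k$, deform the segment into two vertical rays, going upwards if $\omega>0$ and downwards if $\omega<0$. In both cases this gives
\[
w\,k=-k_+-k_-\qquad\text{on }\Rb\setminus\{0\}.
\]
Let $v$ be the Fourier transform of a function in $C_0^\infty(-1,1)$. Integrate $vk_\pm$ over $|\omega|>\delta$ and close the contour in the corresponding half-plane. Only the small semicircle contributes, and each integral tends to $-\pi\Gamma(2\mu+1)v(0)$ as $\delta\to0$. Hence
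\[
\int v\,k\,w\,d\omega=2\pi\,\Gamma(2\mu+1)\,v(0).
\]
Dilation and mollification show that such $v$ are dense, so the identity holds for all admissible $v$. The supremum in (\ref{extremal}) is thus $k(0)/(2\pi\Gamma(2\mu+1))$, and
\[
k(0)=2^{2\mu+1}\,\frac{|\Gamma(\mu+1+is)|^2}{\Gamma(2\mu+2)}.
\]
The constant $c_\mu$ is fixed by $q(A,e)=1$ at $s=0$. $\square$\vspace{0.2cm}

\noindent\textbf{Remark}. The product $\Gamma(\mu+1+is)\Gamma(\mu+1-is)$ also appears in the residue of the one-vortex form factor of \cite{lis}, taken at zero magnetic field and $1+\nu=is$.

\section{Two-point tau function}
\subsection{General setting}
In this subsection $S$ is any self-adjoint unitary operator and $|t|<1$.

\begin{defin}
For orthogonal closed subspaces $V_1,V_2$ put
\[
X=W_{V_1}^{-1/2}\,W_{V_1V_2}\,W_{V_2}^{-1/2},\qquad
f(V_1,V_2)=-\tr\ln(1-X^*X)\in[0,\infty],\qquad\tau=e^{-f}.
\]
\end{defin}
The operator $X$ represents the form $\langle\psi_1,W\psi_2\rangle$ on $V_1\times V_2$ in the norm $\langle\psi,W\psi\rangle^{1/2}$. By the min-max principle its singular values, and therefore $f$, increase with $V_1$ and $V_2$. They also converge along increasing sequences of subspaces with dense union.

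If a $2\times2$ hermitian matrix $(w_{jk})$ has its spectrum in $[1-|t|,1+|t|]$, then $|w_{12}|^2\le t^2w_{11}w_{22}$. Applying this to $W$ on the span of $\psi_1,\psi_2$ gives
\be\label{normX}
\|X\|\le|t|.
\eb
For finite-dimensional subspaces the Schur complement formula gives
\be\label{finite}
\tau(V_1,V_2)=\frac{\det W_{V_1\oplus V_2}}{\det W_{V_1}\det W_{V_2}} .
\eb

\begin{prop}\label{general}
Assume that $f(V_1,V_2)<\infty$.

(i) For a unit vector $e\in V_1$,
\[
\frac{\tau(V_1\ominus e,V_2)}{\tau(V_1,V_2)}=\frac{q(V_1\oplus V_2,e)}{q(V_1,e)} .
\]

(ii) For closed subspaces $V_j'\subset V_j$,
\[
f(V_1,V_2)-f(V_1',V_2)-f(V_1,V_2')+f(V_1',V_2')\ge0 .
\]
\end{prop}
$\blacksquare$ In finite dimensions use (\ref{finite}). Then (i) is Cramer's rule $\det W_{V\ominus e}=q(V,e)\det W_V$. Part (ii) is the Hadamard--Fischer inequality
\[
\det W_{V_1\oplus V_2}\det W_{V_1'\oplus V_2'}\le\det W_{V_1'\oplus V_2}\det W_{V_1\oplus V_2'} .
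\]
Both statements pass to the limit along increasing subspaces. $\square$

\subsection{Fredholm determinant representation}
Let $f_\mu(l)=-\ln\tau_\mu(s,l)$ denote $f(A,B)$ for $S=S[\theta_\mu]$. For $S=S[\theta_m^0]$, scaling shows that $f(A,B)$ depends only on $t$ and $ml$; we denote it by $f^0(ml)$. Conjugation by $\sigma_3$ shows that both functions are even in $t$.

We shall see in Proposition~\ref{long} that $S_{AB}$ is of trace class. Hence
\be\label{fred}
\tau_\mu(s,l)=\det(1-\alpha\delta),\qquad\alpha=tW_A^{-1}S_{AB},\qquad\delta=tW_B^{-1}S_{BA},\qquad S=S[\theta_\mu].
\eb

\begin{prop}\label{rep}
The mutual informations in Theorem~\ref{main} are
\[
I=\sum_\mu g(\mu)I_\mu(l),\qquad I_\mu(l)=\int_0^1f_\mu(l)\,\frac{dt}{t^2},\qquad\phi(x)=\int_0^1f^0(x)\,\frac{dt}{t^2}.
\]
\end{prop}
$\blacksquare$ By (\ref{eta}) and (\ref{finite}), the expression in braces in (\ref{midef}) equals $\frac12\int_{-1}^1f(V_1,V_2)\,dt/t^2$. By monotone convergence, its supremum is obtained by replacing $V_1$ and $V_2$ with the whole regions. It remains to note that $f$ is additive over partial waves and even in $t$. $\square$\vspace{0.2cm}

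This proves (\ref{exact}). Integrals over an imaginary flux were used to compute free field entropies in \cite{ch09}.

\subsection{Long distance estimates}
\begin{prop}\label{long}
The block $S_{AB}$ is of trace class for all $l>0$. For $\mu l\ge1$ and $x\ge1$,
\be\label{decay}
I_\mu(l)\le Ce^{-\mu l/4},\qquad\phi(x)\le Ce^{-x/4}.
\eb
\end{prop}
$\blacksquare$ Let $\Pi_\mu=\{p:|\operatorname{Im}p|\le(\mu+|\operatorname{Re}p|)/2\}$. For $p\in\Pi_\mu$ the numbers $z=\mu\pm ip$ satisfy $|\arg z|\le3\pi/4$, and $|z|$ is comparable to $\mu+|\operatorname{Re}p|$. By Stirling's formula $\ln G(z)-\frac12\ln(z/2)$ is bounded for such $z$. So $\theta_\mu$ and $\theta^0_\mu$ are analytic and bounded in $\Pi_\mu$, uniformly in $\mu\ge\frac12$.

Let $U$ be any bounded analytic function on $\Pi_\mu$, and let $u(x)$ be its convolution kernel. Moving the Fourier integral to the boundary of $\Pi_\mu$ gives
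\[
|u^{(n)}(x)|\le C_{n,x_0}\,\mu^{n+1}e^{-\mu|x|/2}\sup_{\Pi_\mu}|U|\qquad\text{for }\mu|x|\ge x_0>0 .
\]
The block $U_{AB}$ is a Hankel operator with kernel $u(-x-y-l)$, $x,y>0$. Rescale lengths by $\mu$ and apply Proposition~A of the Appendix. It follows that $U\mapsto U_{AB}$ is a bounded map into the trace class. It also follows that, for $\mu l\ge1$, the singular values of $S_{AB}$ satisfy $s_j(S_{AB})\le Cj^{-4}e^{-\mu l/2}$.

Let $0<t<1$ and let $c_j$ be the singular values of $X$. Then $c_j\le t$ by (\ref{normX}), and $c_j\le t(1-t)^{-1}s_j(S_{AB})$. By convexity,
\[
-\ln(1-c_j^2)\le-\frac{\ln(1-t^2)}{t^2}\,c_j^2\le-\frac{\ln(1-t^2)}{\sqrt{1-t}}\;s_j(S_{AB})^{1/2}.
\]
The right side is summable in $j$ and integrable against $dt/t^2$. This gives (\ref{decay}), and it shows that $I_\mu(l)$ and $\phi(x)$ are finite for all $l,x>0$. $\square$\vspace{0.2cm}

In particular, $I$ is finite.

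\subsection{Deformation formula}
Consider the two families of symbols
\[
\text{(a)}\quad\theta=\theta^0_\mu+\lambda(\theta_\mu-\theta^0_\mu),\quad0\le\lambda\le1;\qquad\qquad
\text{(b)}\quad\theta=\theta^0_m,\quad m=e^\lambda .
\]
A dot denotes $\partial_\lambda$. Put $S=S[\theta]$ and $\Phi=\dot\theta(p)\,\sigma_3$, so that $\dot S=\frac i2[\Phi,S]$.

By (\ref{theta}) and (\ref{flat}), $\dot\theta(p)=\int_0^\infty h(x)\sin px\,dx$, where
\[
\text{(a)}\quad h(x)=\frac{e^{-\mu x}}{x}\Bigl(\frac1{\cosh(x/2)}-1\Bigr);\qquad\qquad\text{(b)}\quad h(x)=-me^{-mx}.
\]
The convolution kernel of $\dot\theta$ is a constant multiple of $\sgn x\;h(|x|)$. In case (a), the functions $y\mapsto\mu h(y/\mu)$, $\mu\ge\frac12$, form a bounded set in the Schwartz space of $[0,\infty)$. Rescaling lengths by $\mu$ or by $m$, we obtain from Proposition~A the trace norm bounds
\be\label{blocks}
\begin{array}{lll}
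\text{(a)}&\|\Phi_{AA^c}\|_1,\ \|\Phi_{BB^c}\|_1\le C\mu^{-2},\quad&\|\Phi_{JJ^c}\|_1\le C\mu^{-2}\min(1,\sqrt{\mu l}\,),\\[2pt]
\text{(b)}&\|\Phi_{AA^c}\|_1,\ \|\Phi_{BB^c}\|_1\le C,&\|\Phi_{JJ^c}\|_1+\|\dot\Phi_{JJ^c}\|_1\le C\min(1,\sqrt{ml}\,).
\end{array}
\eb

\begin{prop}\label{deform}
For both families,
\[
\partial_\lambda f(A,B)=\mathcal E_A+\mathcal E_B-\mathcal E_{A\cup B},
\]
where
\be\label{E}
\mathcal E_\Omega=t^2\operatorname{Im}\tr\Bigl[\Phi_{\Omega\Omega^c}S_{\Omega^c\Omega}\,S_\Omega\,(1-t^2S_\Omega^2)^{-1}\Bigr],
\qquad|\mathcal E_\Omega|\le\varpi(t)\,\|\Phi_{\Omega\Omega^c}\|_1 .
\eb
\end{prop}
$\blacksquare$ Write $W_0=W_A\oplus W_B$, so that $\tau=\det(W_0^{-1}W_{A\cup B})$. By the proof of Proposition~\ref{long}, the off-diagonal operator $W_{A\cup B}-W_0$ is differentiable in trace norm. The operator $D=W_{A\cup B}^{-1}-W_0^{-1}$ is of trace class. Differentiating the determinant, and noting that $W_0^{-1}(\dot W_{A\cup B}-\dot W_0)$ has zero trace, we get
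\be\label{jacobi}
\partial_\lambda\ln\tau=\tr\bigl(D\,\dot W_{A\cup B}\bigr).
\eb

Split $\Phi=\Phi'+\Phi''$, where $\Phi'$ is the block-diagonal part with respect to $A\oplus J\oplus B$. Conjugating $S$ by $e^{i\lambda\Phi'/2}$ leaves $\tau$ unchanged. Formula (\ref{jacobi}) applies to that family as well, so $\Phi'$ contributes nothing to it.

The remainder $\Phi''$ is of trace class by (\ref{blocks}). Its contribution to (\ref{jacobi}) therefore splits into three traces, and equals $\mathcal E_{A\cup B}-\mathcal E_A-\mathcal E_B$ with
\[
\mathcal E_\Omega=\frac{it}2\tr\bigl(W_\Omega^{-1}[\Phi'',S]_\Omega\bigr).
\]
The term $[\Phi''_\Omega,S_\Omega]$ drops out because $S_\Omega$ commutes with $W_\Omega$. Also $\Phi''_{\Omega\Omega^c}=\Phi_{\Omega\Omega^c}$ for each of the three regions. Hence
\[
\mathcal E_\Omega=-t\operatorname{Im}\tr\bigl(\Phi_{\Omega\Omega^c}S_{\Omega^c\Omega}W_\Omega^{-1}\bigr).
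\]
Conjugation by $\sigma_3$ shows that this trace is odd in $t$. We may thus replace $W_\Omega^{-1}$ by its odd part $-tS_\Omega(1-t^2S_\Omega^2)^{-1}$, which gives the formula in (\ref{E}).

Finally, $S^2=1$ implies $S_{\Omega^c\Omega}^*S_{\Omega^c\Omega}=1-S_\Omega^2$. The operator that multiplies $\Phi_{\Omega\Omega^c}$ in (\ref{E}) consequently has norm at most
\[
\sup_{|c|\le1}\frac{|c|\sqrt{1-c^2}}{1-t^2c^2}\le\frac1{\sqrt{1-t^2}}.\qquad\square
\]

\subsection{Shift of the mass}
The step $\mu\to\mu+1$ is a Schlesinger-type transformation: it changes each half-line by a single vector.

\begin{prop}\label{shift}
For fixed $s$ and $\mu\ge\frac12$,
\[
\lim_{l\to0}\bigl[f_{\mu+1}(l)-f_\mu(l)\bigr]=2\ln\frac{|\Gamma(\mu+1+is)|^2}{\Gamma(\mu+1)^2}.
\]
\end{prop}
$\blacksquare$ Since $G(z)G(z+1)=(z+\frac12)/2$, we have
\[
e^{i\theta_\mu+i\theta_{\mu+1}}=\varrho(p):=\frac{\mu+\frac12+ip}{\mu+\frac12-ip}.
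\]
The unitary operator $Y(\psi_1,\psi_2)=(\varrho\psi_2,\psi_1)$ therefore satisfies $YS[\theta_{\mu+1}]=S[\theta_\mu]Y$. As $\varrho$ is a single Blaschke factor,
\[
A':=YA=A\ominus e,\qquad B':=YB=B\oplus e_l ,
\]
where $e$ is given by (\ref{e}) and $e_l(x)=e(x-l)$. Thus $\tau_{\mu+1}=\tau(A',B')$, computed with $S=S[\theta_\mu]$. Two applications of Proposition~\ref{general}(i) give
\[
\frac{\tau_{\mu+1}}{\tau_\mu}=\frac{q(A\oplus B,e)}{q(A'\oplus B',e_l)}\cdot\frac{q(B',e_l)}{q(A,e)} .
\]
As $l\to0$, the projections on $A\oplus B$ and on $A'\oplus B'$ tend strongly to the identity, and $e_l\to e$. The numerator and the denominator of the first factor both tend to $\langle e,W^{-1}e\rangle$.

By translation invariance $q(B',e_l)=q(A^c\oplus e,e)$. Taking Schur complements with respect to $A^c$, we find
\[
\frac1{q(A^c\oplus e,e)}=\bigl\langle e,(W_A-W_{AA^c}W_{A^c}^{-1}W_{A^cA})e\bigr\rangle
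=\bigl\langle e,\bigl((W^{-1})_A\bigr)^{-1}e\bigr\rangle=(1-t^2)\,q(A,e).
\]
The last step uses $W^{-1}=(1-tS)/(1-t^2)$ and the evenness of $q(A,e)$ in $t$. Hence $\tau_\mu/\tau_{\mu+1}\to(1-t^2)q(A,e)^2$, and Proposition~\ref{onev} completes the proof. $\square$

\section{Flat space limit}
\subsection{Comparison of the tau functions}
\begin{prop}\label{compare}
Let $\mu\ge\frac12$, $l,x>0$ and $0<t<1$. Then
\begin{align}
f_\mu(l)-f^0(\mu l)&=b_\mu+O\bigl(\varpi(t)\,\mu^{-2}\min(1,\sqrt{\mu l}\,)\bigr),\label{c1}\\
x\partial_xf^0(x)&=-2s^2+O\bigl(\varpi(t)\min(1,\sqrt x\,)\bigr),\label{c2}\\
|(x\partial_x)^2f^0(x)|&\le Ct^2(1-t)^{-2}\sqrt x,\label{c3}
\end{align}
where $|b_\mu|\le C\varpi(t)\mu^{-2}$ and
\be\label{b}
b_\mu=2\int_0^\infty e^{-\mu x}\left(\frac{\sin^2(sx/2)}{\sinh^2(x/2)}-s^2\right)\frac{dx}x .
\eb
\end{prop}
$\blacksquare$ Integrate Proposition~\ref{deform} along the family (a). The terms $\mathcal E_A$ and $\mathcal E_B$ do not depend on $l$, by translation invariance. Define $b_\mu=\int_0^1(\mathcal E_A+\mathcal E_B)\,d\lambda$. Since the complement of $A\cup B$ is $J$, the bounds (\ref{blocks}) and (\ref{E}) give (\ref{c1}) and the estimate for $b_\mu$.

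For the family (b) we have $\partial_\lambda=x\partial_x$ with $x=ml$. The sum $\mathcal E_A+\mathcal E_B$ is independent of $l$ and, by scaling, of $m$. Call it $-\gamma$. We obtain (\ref{c2}) with $\gamma$ in place of $2s^2$. Differentiating the formula (\ref{E}) for $\mathcal E_{A\cup B}$ once more, and using $\|\dot S\|\le C$ and (\ref{blocks}), we get (\ref{c3}).

It remains to identify $\gamma$ and $b_\mu$. Fix $s$. Inserting these estimates into Proposition~\ref{shift} gives
\[
b_{\mu+1}-b_\mu-\gamma\ln\Bigl(1+\frac1\mu\Bigr)=2\ln\frac{|\Gamma(\mu+1+is)|^2}{\Gamma(\mu+1)^2}
=-8\int_0^\infty\frac{e^{-\mu x}\sin^2(sx/2)}{e^x-1}\,\frac{dx}x .
\]
As $\mu\to\infty$, the left side is $-\gamma/\mu+O_s(\mu^{-2})$ and the right side is $-2s^2/\mu+O_s(\mu^{-2})$. Hence $\gamma=2s^2$. Since $\ln(1+1/\mu)=\int_0^\infty e^{-\mu x}(1-e^{-x})\,dx/x$, the integral (\ref{b}) satisfies the same recurrence as $b_\mu$. Both tend to zero as $\mu\to\infty$, so they coincide. $\square$\vspace{0.2cm}

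\noindent\textbf{Remark}. The integral (\ref{b}) can be expressed through Barnes functions. Constants of this type occur in the one-point functions of \cite{doyon} and in \cite{lis2}. What we need in addition is the uniformity of (\ref{c1}).\vspace{0.2cm}

We now integrate against $dt/t^2$, using
\[
\int_0^\infty\frac{\pi s^2\,ds}{\sinh^2\pi s}=\frac16,\qquad
\int_0^\infty\frac{\pi\sin^2(sy)\,ds}{\sinh^2\pi s}=\frac{y\coth y-1}2 .
\]
The integrand in (\ref{b}) has constant sign, so the order of integration may be exchanged. The result is
\be\label{Icomp}
I_\mu(l)=\phi(\mu l)+\beta_\mu+O\bigl(\mu^{-2}\min(1,\sqrt{\mu l}\,)\bigr),
\eb
\be\label{beta}
\beta_\mu=\int_0^\infty e^{-2\mu y}\left(\frac{y\coth y-1}{\sinh^2y}-\frac13\right)\frac{dy}y=-\frac1{30\mu^2}+O(\mu^{-4}).
\eb

\subsection{Regularity of the flat mutual information}
\begin{prop}\label{reg}
The function $\phi$ is $C^1$, nonincreasing and convex, and
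\be\label{phi0}
x\phi'(x)=-\tfrac13+O(\sqrt x\,)\qquad\text{as }x\to0 .
\eb
The total variation of $x\phi'(x)$ on $[l,\infty)$ is $o(\ln\frac1l)$ as $l\to0$.
\end{prop}
$\blacksquare$ Differentiability and (\ref{phi0}) follow from (\ref{c2}). For each $t$ the function $f^0$ is nonincreasing, because $f$ is monotone in the subspaces. Apply Proposition~\ref{general}(ii) to the half-lines $A$, $B$ and to the same half-lines shortened by $h>0$. This gives $f^0(x)-2f^0(x+h)+f^0(x+2h)\ge0$, so $f^0$ is convex.

Let $u$ be any convex nonincreasing $C^1$ function. From $d(xu')=u'dx+x\,du'$ and an integration by parts,
\be\label{var}
\Var_{[x_1,x_2]}(xu')\le x_1|u'(x_1)|+2\bigl(u(x_1)-u(x_2)\bigr).
\eb
In particular $x\phi'$ has finite variation on $[1,\infty)$.

Fix $0<\delta<1$ and write $\phi=\phi_1+\phi_2$, where $\phi_1$ and $\phi_2$ are the integrals over $t<1-\delta$ and over $t>1-\delta$. By (\ref{c3}), $\Var_{(0,1]}(x\phi_1')\le C\delta^{-2}$. By (\ref{c2}) and $s^2\le C\varpi(t)$, we have $|x\phi_2'|\le C\sqrt\delta$. Then (\ref{var}) gives $\Var_{[l,1]}(x\phi_2')\le C\sqrt\delta\,(1+\ln\frac1l)$. Divide by $\ln\frac1l$, let $l\to0$, and then let $\delta\to0$. $\square$\vspace{0.2cm}

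To isolate the logarithmic singularity of $\phi$, write
\[
\phi(x)=\tfrac13E_1(x)+\chi(x),\qquad E_1(x)=\int_x^\infty e^{-v}\,\frac{dv}v .
\]
By (\ref{decay}) and Proposition~\ref{reg}, $\chi$ is bounded and decays exponentially, and $\chi'\in L^1(0,\infty)$. The same facts show that $\kappa_2$ and $\kappa_3$ are finite and positive.

\section{Summation over partial waves}
Since $l^{-1}=R/\varepsilon+O(\varepsilon/R)$, it suffices to prove (\ref{d2}) and (\ref{d3}) with $R/\varepsilon$ replaced by $1/l$.

\subsection{$d=2$}
Here $\mu=\frac12,\frac32,\ldots$ By (\ref{Icomp}) and dominated convergence,
\be\label{sum2}
I=2\sum_\mu\phi(\mu l)+2\sum_\mu\beta_\mu+o(1).
\eb
Let $P(v)=v-\lfloor v+\frac12\rfloor$, a periodic function with mean zero. Integration by parts and the Riemann--Lebesgue lemma give
\[
\sum_\mu\chi(\mu l)-\frac1l\int_0^\infty\chi(x)\,dx=\int_0^\infty P(x/l)\,\chi'(x)\,dx=o(1).
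\]
Next, $\int_0^\infty E_1\,dx=1$ and $\int_0^\infty\bigl(\frac1{y\sinh y}-\frac1{y^2}\bigr)dy=-\ln2$, so that
\[
\sum_\mu E_1(\mu l)=\int_l^\infty\frac{dv}{2v\sinh(v/2)}=\frac1l-\frac{\ln2}2+o(1).
\]
The first term of (\ref{sum2}) is therefore $\kappa_2/l-\frac13\ln2+o(1)$.

Summing the geometric series in (\ref{beta}), we find
\[
2\sum_\mu\beta_\mu=\frac12\int_{-\infty}^\infty\left(\frac{\cosh y}{\sinh^4y}-\frac1{y\sinh^3y}-\frac1{3y\sinh y}\right)dy .
\]
The integrand is regular at $y=0$. Its residue at $y=i\pi n$, $n\ge1$, is $-i(-1)^n\bigl(\frac1{\pi^3n^3}+\frac1{6\pi n}\bigr)$. Move the contour to $\operatorname{Im}y=\pi(N+\frac12)$. On this line the first term is a total derivative and the other two contribute $O(1/N)$. Letting $N\to\infty$,
\[
2\sum_\mu\beta_\mu=\sum_{n\ge1}(-1)^n\left(\frac1{\pi^2n^3}+\frac1{6n}\right)=-\frac{3\zeta(3)}{4\pi^2}-\frac{\ln2}6 .
\]
The constant term in (\ref{sum2}) is thus $-\frac12\ln2-\frac{3\zeta(3)}{4\pi^2}$, which proves (\ref{d2}).

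\subsection{$d=3$}
Now $\mu=1,2,\ldots$ and $g=4\mu$. Put $L=\ln\frac1l$. We first sum $4\mu\,(I_\mu(l)-\phi(\mu l))$, in three ranges.
\begin{itemize}
\item For $\mu\le1/l$, the relations (\ref{Icomp}) and (\ref{beta}) give $-\frac2{15}L+O(1)$.
\item For $1/l<\mu\le12L/l$, each term is $O(1/\mu)$ by (\ref{Icomp}) and (\ref{beta}), and the sum is $O(\ln L)$.
\item For $\mu>12L/l$, the sum is $o(1)$ by (\ref{decay}).
\end{itemize}

It remains to sum $4\mu\,\phi(\mu l)$. We have $\int_0^\infty xE_1\,dx=\frac12$ and
\[
\sum_\mu\mu E_1(\mu l)=\int_l^\infty\frac{dv}{4v\sinh^2(v/2)}=\frac1{2l^2}-\frac L{12}+O(1).
\]
Set $\Psi(x)=x\chi(x)$. Then $\Psi'=\chi+x\phi'+\frac13e^{-x}$, whose variation on $[l,\infty)$ is $o(L)$ by Proposition~\ref{reg}. The trapezoidal rule gives
\[
\sum_{\mu\ge1}\Psi(\mu l)=\frac1l\int_l^\infty\Psi\,dx+\frac{\Psi(l)}2+O\bigl(l\Var_{[l,\infty)}\Psi'\bigr)=\frac1l\int_0^\infty\Psi\,dx+o(lL),
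\]
where we used that $\Psi(x)=O(x)$. Therefore
\[
\sum_\mu4\mu\,\phi(\mu l)=\frac{\kappa_3}{l^2}-\frac L9+o(L).
\]
Since $\frac2{15}+\frac19=\frac{11}{45}$, we obtain (\ref{d3}). The proof of Theorem~\ref{main} is complete.

\section{Concluding remarks}
Theorem~\ref{main} concerns one free field, and the predictions remain open for interacting theories. The scalar field has a similar determinant representation. Its boundary spaces are, however, Sobolev spaces of order $\pm\frac12$, on which the sharp splitting used in Proposition~\ref{deform} is unbounded. We have not treated that case.

For $d\ge4$ the multiplicities grow like $\mu^{d-2}$, and the error in (\ref{Icomp}) hides the universal term. One would need further terms of the large $\mu$ expansion, with bounds that are still integrable against the weight in (\ref{exact}).

We expect $\tau_\mu$ to be the continuation of the tau function of \cite{pbt,lis} to the fluxes $\pm is$. Formula (\ref{exact}) would then express the mutual information at every separation through Painlev\'e~VI transcendents, with $\phi$ given by the Painlev\'e~V limit as in \cite{cfh}. This identification has been neither proved nor used here. The differential equation may give access to the higher terms just mentioned.

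\addcontentsline{toc}{section}{Appendix}
\section*{Appendix}
\textbf{Proposition A}. \emph{Let $h$ range over a bounded subset of the Schwartz space of $[0,\infty)$, and let $K_h$ be the operator on $L^2(\Rb_+)$ with kernel $h(x+y)$. Then, uniformly in $h$,}
\[
s_j(K_h)\le Cj^{-4},\qquad\|\mathbf 1_{(0,l)}K_h\|_1\le C\min(1,\sqrt l\,),
\]
\emph{where $C$ depends only on the bounded set.}\vspace{0.1cm}

\noindent$\blacksquare$ Extend $h$ to a Schwartz function on $\Rb$ by a continuous linear extension operator. Choose a smooth function $\xi$ equal to $1$ on $[0,\infty)$ and to $0$ on $(-\infty,-1]$. Then $K_h$ is a compression of the operator $K$ on $L^2(\Rb)$ with kernel $\xi(x)\xi(y)h(x+y)$. These kernels form a bounded set in the Schwartz space of $\Rb^2$.

Let $\Lambda=-\partial_x^2+x^2$, whose eigenvalues are $1,3,5,\ldots$ The operators $K\Lambda^4$ are uniformly bounded. This gives $s_j(K)\le Cj^{-4}$, and in particular $\|K\|_1\le C$. The kernels of $K\Lambda$ also form a bounded set in the Schwartz space, so that
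\[
\|\mathbf 1_{(0,l)}K\|_1\le\|\mathbf 1_{(0,l)}K\Lambda\|_2\,\|\Lambda^{-1}\|_2\le C\sqrt l ,
\]
where $\|\cdot\|_2$ is the Hilbert--Schmidt norm. $\square$

\begin{thebibliography}{99}
\bibitem{cfh} H. Casini, C. D. Fosco, M. Huerta, \emph{Entanglement and alpha entropies for a massive Dirac field in two dimensions}, J. Stat. Mech. (2005), P07007.
\bibitem{ch09} H. Casini, M. Huerta, \emph{Entanglement entropy in free quantum field theory}, J. Phys. A \textbf{42} (2009), 504007.
\bibitem{ch12} H. Casini, M. Huerta, \emph{On the RG running of the entanglement entropy of a circle}, Phys. Rev. D \textbf{85} (2012), 125016.
\bibitem{chmp} H. Casini, M. Huerta, J. M. Mag\'an, D. Pontello, \emph{Logarithmic coefficient of the entanglement entropy of a Maxwell field}, Phys. Rev. D \textbf{101} (2020), 065020.
\bibitem{chm} H. Casini, M. Huerta, R. C. Myers, \emph{Towards a derivation of holographic entanglement entropy}, JHEP \textbf{05} (2011), 036.
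\bibitem{chmy} H. Casini, M. Huerta, R. C. Myers, A. Yale, \emph{Mutual information and the F-theorem}, JHEP \textbf{10} (2015), 003.
\bibitem{ctt} H. Casini, E. Test\'e, G. Torroba, \emph{Markov property of the conformal field theory vacuum and the a theorem}, Phys. Rev. Lett. \textbf{118} (2017), 261602.
\bibitem{doyon} B. Doyon, \emph{Two-point correlation functions of scaling fields in the Dirac theory on the Poincar\'e disk}, Nucl. Phys. B \textbf{675} (2003), 607--630.
\bibitem{fls} F. Finster, M. Lottner, A. V. Sobolev, \emph{The fermionic entanglement entropy and area law for the relativistic Dirac vacuum state}, Adv. Theor. Math. Phys. \textbf{28} (2024).
\bibitem{griffith} J. L. Griffith, \emph{Hankel transforms of functions zero outside a finite interval}, J. Proc. Roy. Soc. New South Wales \textbf{89} (1955), 109--115.
\bibitem{hs} S. Hollands, K. Sanders, \emph{Entanglement measures and their properties in quantum field theory}, Springer, 2018.
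\bibitem{hlw} C. Holzhey, F. Larsen, F. Wilczek, \emph{Geometric and renormalized entropy in conformal field theory}, Nucl. Phys. B \textbf{424} (1994), 443--467.
\bibitem{hv} M. Huerta, G. van der Velde, \emph{Modular Hamiltonian in the semi infinite line, part II: dimensional reduction of Dirac fermions in spherically symmetric regions}, JHEP (2024).
\bibitem{kps} I. R. Klebanov, S. S. Pufu, B. R. Safdi, \emph{F-theorem without supersymmetry}, JHEP \textbf{10} (2011), 038.
\bibitem{lis} O. Lisovyy, \emph{On Painlev\'e VI transcendents related to the Dirac operator on the hyperbolic disk}, J. Math. Phys. \textbf{49} (2008), 093507; arXiv:0710.5744.
\bibitem{lis2} O. Lisovyy, \emph{Dyson's constant for the hypergeometric kernel}, in: New trends in quantum integrable systems, World Scientific, 2011.
\bibitem{lx} R. Longo, F. Xu, \emph{Relative entropy in CFT}, Adv. Math. \textbf{337} (2018), 139--170.
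\bibitem{pbt} J. Palmer, M. Beatty, C. A. Tracy, \emph{Tau functions for the Dirac operator on the Poincar\'e disk}, Comm. Math. Phys. \textbf{165} (1994), 97--173.
\bibitem{sol} S. N. Solodukhin, \emph{Entanglement entropy, conformal invariance and extrinsic geometry}, Phys. Lett. B \textbf{665} (2008), 305--309.
\bibitem{thaller} B. Thaller, \emph{The Dirac equation}, Springer, 1992.
\bibitem{vmv} K. Van Acoleyen, M. Mari\"en, F. Verstraete, \emph{Entanglement rates and area laws}, Phys. Rev. Lett. \textbf{111} (2013), 170501.
\bibitem{widom} H. Widom, \emph{Asymptotic behavior of block Toeplitz matrices and determinants}, Adv. Math. \textbf{13} (1974), 284--322.
\end{thebibliography}

\end{document}
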